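\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\TV}{TV}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Lebesgue spectrum for time-changes of nilflows]
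{Fractional Cohomological Equations and Lebesgue Spectrum for Time-Changes of Nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Key words and phrases:} Nilflow, time-change, countable Lebesgue spectrum, fractional cohomological equation}

\begin{abstract}
We prove that a prevalent smooth time-change of a Heisenberg nilflow of Roth type has countable Lebesgue spectrum. For typical time-changes, this confirms the spectral type conjectured by Avila, Forni and Ulcigrai and answers a question of Forni and Kanigowski. The same result holds for almost every nilflow on every non-toral compact nilmanifold. In step at least three it holds under an algebraic condition, with no Diophantine assumption.

The proof solves fractional cohomological equations of every order $r<\frac12$ for the pair correlations of an orbit. We also show that the usual Diophantine condition does not suffice: there is a Diophantine nilflow in dimension five all of whose smooth time-changes are measurably trivial.
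\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\cX=N/\Gamma$ be the quotient of a connected, simply connected, non-abelian nilpotent Lie group by a lattice, and let $\mu$ be its Haar probability measure. Each $X\in\fn=\mathrm{Lie}(N)$ generates a \emph{nilflow} $\phi_t(x)=\exp(tX)x$. We write
\[
S_tf(x)=\int_0^tf(\phi_sx)\,ds .
\]
For a positive function $\alpha\in C^\infty(\cX)$, the \emph{time-change} $h^\alpha$ is the flow generated by $\alpha^{-1}X$. It preserves $\alpha\mu$ and satisfies $h^\alpha_{S_t\alpha(x)}(x)=\phi_t(x)$. We use the following terms.
\begin{itemize}
\item $h^\alpha$ has \emph{countable Lebesgue spectrum} if its Koopman representation on the orthogonal complement of the constants in $L^2(\alpha\mu)$ is a sum of countably infinitely many copies of the regular representation of $\RR$. Such a flow is mixing.

\smallskip
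\item $h^\alpha$ is \emph{measurably trivial} if $S_t\alpha=t\int\alpha\,d\mu+u\circ\phi_t-u$ for a measurable $u$. It is then isomorphic to a nilflow, so it is not weakly mixing.

\smallskip
\item A property holds for a \emph{prevalent} time-change if the positive $\alpha$ for which it fails form a Borel subset of $C^\infty(\cX,\RR)$ all of whose translates are null for one Borel probability measure.
\end{itemize}
Prevalence is the standard translation-invariant meaning of ``almost every'' in infinite dimensions \cite{Ch}, \cite{HSY}. It implies $C^\infty$ density.

\subsection{Background, earlier results, and obstacles}
A nilflow has a toral factor and therefore has eigenfunctions. A time-change can destroy them. Avila, Forni and Ulcigrai \cite{AFU} proved that, within a dense class, the measurably non-trivial time-changes of an ergodic flow on the three-dimensional Heisenberg nilmanifold are mixing. This was extended to filiform nilflows by Ravotti \cite{Ra} and to all nilflows by Avila, Forni, Ravotti and Ulcigrai \cite{AFRU}. Forni and Kanigowski obtained rates of mixing for generic time-changes of Heisenberg nilflows \cite{FK1}, and multiple mixing for those of bounded type \cite{FK2}.

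The spectral type has remained open. In \cite{AFU} the mixing time-changes constructed there are conjectured to have countable Lebesgue spectrum. The question of absolute continuity is raised again in \cite{FK1}. According to \cite{FK2}, even for bounded type it is unclear whether these flows have any absolutely continuous component.

More is known for other parabolic flows. Smooth time-changes of horocycle flows have Lebesgue maximal spectral type by Forni and Ulcigrai \cite{FU}; see also Tiedra de Aldecoa \cite{Ti}. Fayad, Forni and Kanigowski \cite{FFK} proved countable Lebesgue spectrum for these flows and for a class of Kochergin flows. The arguments of \cite{FU}, \cite{FFK} derive square-integrable correlations from shearing along the orbits. For a time-changed nilflow this shear has size about $t^{1/2}$. As noted in \cite{FK1}, this is at best borderline for square-integrability, even before one accounts for the points where the shear is small.

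\subsection{The fractional cohomological equation}\label{sec:frac}
Write $u\circ\phi_t=\int e^{2\pi\ii\xi t}\,dE(\xi)u$ for $u\in L^2(\mu)$, and let $|X|^r=\int|\xi|^rdE(\xi)$. The equation
\begin{equation}\label{eq:frac}
|X|^r\psi=u
\end{equation}
has an $L^2$ solution exactly when
\[
\norm{u}_{-r}^2:=\int|\xi|^{-2r}\,d\langle E(\xi)u,u\rangle
\]
is finite, and $\norm u_{-r}$ is then the least norm of a solution.

Our starting point is an idea of Z.~J.~Wang \cite{Wa}. The classical equation $X\psi=u$ over a nilflow has infinitely many obstructions \cite{FF}. Wang observed that \eqref{eq:frac} has none when $r<\frac12$. Moreover, in a Heisenberg representation its solution is controlled by one derivative of $u$, taken in the direction conjugate to $X$. She used these partial estimates, together with a splitting of multiple correlations into two blocks, to prove quantitative mixing for automorphisms. We apply them to four-point correlations of the nilflow itself.

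\subsection{Main contributions}
\begin{enumerate}
\item \emph{The spectral type.} We determine the maximal spectral type and the multiplicity for prevalent time-changes. To our knowledge, no smooth time-change of a nilflow was previously known to have purely absolutely continuous spectrum.

\item \emph{Arbitrary step.} The result covers almost every nilflow on every non-toral nilmanifold. In step at least three it also covers Liouville frequencies.

\item \emph{A limit to what is true.} We construct a Diophantine nilflow that has no weakly mixing smooth time-change.
\end{enumerate}

\subsection{Overview of the results}
Let $\fn=\fn_1\supset\fn_2\supset\cdots$ be the descending central series, with the rational structure given by $\Gamma$. Let $U\mapsto\bar U$ be the projection to $\fa=\fn/\fn_2$, and let $\Lambda\subset\fa$ be the image of $\log\Gamma$. The flow $\phi$ is ergodic if and only if $\bar X$ lies in no proper rational subspace of $\fa$. It is then minimal and uniquely ergodic \cite{AGH}.

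\subsubsection{Countable Lebesgue spectrum}
\begin{definition}\label{de:adm}
We call $X$ \emph{admissible} if $\phi$ is ergodic and one of the following conditions holds.
\begin{enumerate}
\item[(A)] $[X,[X,\fn]]\not\subset\fn_4$.
\item[(B)] There are a non-zero rational linear form $\lambda$ on $\fn_2/\fn_3$ and $\rho_0>0$ such that $\omega(\bar U,\bar U'):=\lambda([U,U'])$ satisfies, for every $\epsilon>0$ and some $c_\epsilon>0$,
\[
|\omega(\bar X,v)|\ge c_\epsilon|v|^{-1-\epsilon}\qquad\text{for all }v\in\Lambda\setminus\{0\}\text{ with }\dist(v,\RR\bar X)\le\rho_0 .
\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{th:main}
If $X$ is admissible, then a prevalent smooth time-change of $\phi$ has countable Lebesgue spectrum.

More precisely, there is a centered Gaussian random function $\beta\in C^\infty(\cX,\RR)$ with the following property. For every $\alpha_0\in C^\infty(\cX,\RR)$, almost surely on the event $\{\alpha_0+\beta>0\}$, the flow $h^{\alpha_0+\beta}$ has countable Lebesgue spectrum.
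\end{theorem}

A real number $\vartheta$ is of \emph{Roth type} if, for every $\epsilon>0$, one has $|q\vartheta-p|\ge c_\epsilon q^{-1-\epsilon}$ for all integers $p$ and $q\geq1$. Numbers of bounded type and algebraic irrationals are examples.

\begin{corollary}\label{cor:main}
The conclusion of Theorem \ref{th:main} holds in each of the following cases.
\begin{enumerate}
\item $\cX$ is a three-dimensional Heisenberg nilmanifold, and the slope of $\bar X$ in a basis of $\Lambda$ is of Roth type.
\item $\cX$ is any non-toral compact nilmanifold, and $\bar X$ lies outside a Lebesgue null subset of $\fa$.
\item $N$ has step at least three, $\dim\fa=2$, and $\phi$ is ergodic. This includes all ergodic filiform nilflows of step at least three.
\end{enumerate}
\end{corollary}
Admissibility in these cases is checked in Appendix \ref{sec:app}.

\subsubsection{A Diophantine nilflow with only trivial time-changes}
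We call $\bar X$ \emph{Diophantine} if there are $c,\tau>0$ such that $|l(\bar X)|\ge c|l|^{-\tau}$ for all non-zero $l$ in the dual lattice of $\Lambda$.

\begin{theorem}\label{th:ex}
On the standard five-dimensional Heisenberg nilmanifold there is a nilflow with $\bar X$ Diophantine all of whose smooth time-changes are measurably trivial.
\end{theorem}

\begin{remark}(\emph{Comparison with earlier results})
Theorem \ref{th:ex} shows that admissibility cannot be replaced by the Diophantine condition. It also bears on Problems 2 and 3 of \cite{AFRU}: for this flow, the mixing alternative in the dichotomy of that paper never occurs. By \cite{FF}, the transfer functions $u$ are in general not smooth.
\end{remark}

\subsection{Scope and further questions}
Theorem \ref{th:main} is an almost sure statement. We do not prove that \emph{every} mixing time-change has Lebesgue spectrum. In particular, the conjecture of \cite{AFU} remains open for the trigonometric polynomials considered there. We also leave open the Heisenberg nilflows that are not of Roth type.

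\section{Proof strategy and new ingredients}

\subsection{From the spectrum to a coincidence problem}
Formally, the spectral density of $f/\alpha$ for the flow $h^\alpha$ is
\[
\theta\longmapsto\int_\RR\int_\cX e^{-2\pi\ii\theta S_t\alpha(x)}f(\phi_tx)\overline{f(x)}\,d\mu\,dt .
\]
We restrict to $|t|\asymp T$ and take the second moment in a random $\alpha$. The use of random cocycles to produce Lebesgue spectrum goes back to Helson and Parry \cite{HP}. The second moment is governed by the triples $(t,x,x')$ for which $S_tg(x)$ and $S_tg(x')$ almost agree for all the functions $g$ from which $\beta$ is built. Since $t$ ranges over an interval of length about $T$, we need such coincidences to have probability $O(T^{-1-\delta})$.

\subsection{The role of the exponent $\frac12$}
We collect these functions $g$ into one Hilbert space valued function $\Psi$ of large central frequency. Inner products of ergodic integrals of $\Psi$ are ergodic integrals of the functions $K_h=\langle\Psi\circ\phi_h,\Psi\rangle$. Their variance is a four-point correlation, which we treat as a correlation of two blocks $K_h$ and $K_{h'}$.

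We estimate it by solving \eqref{eq:frac} for $K_h$ with $r$ close to $\frac12$. Partial estimates are essential here, because the full Sobolev norms of $K_h$ grow with $h$. The conclusion is that, for most $x$, the normalized curve $t\mapsto S_t\Psi(x)$ has almost the same inner products as the curve $t\mapsto\one_{[0,t]}$ in $L^2(\RR)$.

\subsection{Passing the borderline}
Take $Y$ with $Z=[X,Y]$ central. Moving $x$ along $Z$ or $Y$ changes $S_t\Psi(x)$ smoothly, and each of these directions contributes a factor $T^{-1/2}$ to the coincidence probability. This gives exactly the borderline $T^{-1}$.

The extra power comes from the flow direction. Moving $x$ by $\phi_u$ changes the two ends of the orbit segment by vectors of size $\sqrt u$. A coincidence can survive only if these two vectors nearly cancel. If this fails on many scales, the coincidence set has gaps in $u$. If it happens on many scales, then $t$ lies in a set with gaps. Either way we gain a power of $T$.

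\section{Notation and preparatory steps}\label{sec:prep}

\subsection{Basic notation}
Put $e(s)=e^{2\pi\ii s}$. Inner products are linear in the first variable. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\cX$, on $X$ and on fixed choices, but not on the parameters $m$ and $T$ below. For $U\in\fn$ let $Uf(x)=\frac d{ds}f(\exp(sU)x)|_{s=0}$. Then
\begin{equation}\label{eq:Ad}
U(f\circ\phi_t)=\big((e^{t\,\mathrm{ad}X}U)f\big)\circ\phi_t .
\end{equation}

\subsection{Passing to a factor}\label{sec:factor}
Let $X$ be admissible. In case (A), put $k=3$ and choose $W\in\fn$ and a rational form $\lambda$ on $\fn_3/\fn_4$ with $\lambda([X,[X,W]])\neq0$. In case (B), put $k=2$ and use the given $\lambda$. The kernel of $\lambda$ in $\fn_k$ is a rational ideal. Dividing by it gives a factor nilmanifold $\cY$ of step $k$.

Until the end of Section \ref{sec:sep} we work on $\cY$, and the letters $N,\Gamma,\fn,\mu,X,\phi$ refer to this factor. Thus $\fn_k=\RR Z$, where $\exp Z$ generates $\Gamma_k:=\Gamma\cap N_k$ and $N_k=\exp\fn_k$. We normalize $\lambda(Z)=1$.

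If $k=3$, we rescale $W$ and put $Y=[X,W]$, so that
\begin{equation}\label{eq:triple}
[X,Y]=Z .
\end{equation}
If $k=2$, we choose any $Y$ satisfying \eqref{eq:triple}. This is possible because the radical of $\omega$ is a proper rational subspace, so it does not contain $\bar X$.

Bracketing with $X$ shows that $X,Y$, and also $W$ if $k=3$, are linearly independent modulo $Z$. We fix a complement $V$ of $\RR Z$ in $\fn$ that contains them. We use the coordinates $\exp(v+zZ)$, $v\in V$, and the Haar measure $dv\,dz$ on $N$.

\subsection{The vector-valued observable}\label{sec:probe}
Fix a smooth $b_0\ge0$ on $V$ with $\int b_0^2=1$, supported in $\{|v|\le\epsilon_0\}$, where $\epsilon_0$ is a small constant. For a large integer $m$ put
\[
\rho=m^{-1/2},\qquad b\big(\exp(v+zZ)\big)=e(mz)\,\rho^{-\dim V/2}\,b_0(v/\rho).
\]
Let $\cH=L^2(\Gamma\backslash N)$ and define $\Psi:\cY\to\cH$ by
\[
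\Psi(a\Gamma)(\Gamma n)=\sum_{\gamma\in\Gamma/\Gamma_k}b(a\gamma n).
\]
Unfolding the integral gives
\begin{equation}\label{eq:kernel}
K_h(a\Gamma):=\big\langle\Psi(\phi_ha\Gamma),\Psi(a\Gamma)\big\rangle=\sum_{\gamma\in\Gamma/\Gamma_k}\kappa\big(\exp(hX)\,a\gamma a^{-1}\big),
\end{equation}
where $\kappa(g)=\int_{N/\Gamma_k}b(gn)\overline{b(n)}\,dn$. We have $|\kappa|\le1$ and $\kappa(\exp(zZ)g)=e(mz)\kappa(g)$. For small $\epsilon_0$, the function $\kappa$ is supported in $\{|v|\le\rho\}$. Hence $K_h$ and its derivatives vanish outside the closed set
\[
E_h=\{x:\ \phi_hx=\exp(v+zZ)x\ \text{ for some }|v|\le\rho,\ z\in\RR\}.
\]

\begin{lemma}\label{le:probe}
There is $h_0>0$ such that the following hold for all large $m$.
\begin{enumerate}
\item $\Psi(\exp(zZ)x)=e(mz)\Psi(x)$, and $\norm{U_1\cdots U_p\Psi(x)}\lesssim\rho^{-p}$ for fixed $p\ge0$ and $U_1,\dots,U_p\in V$. In particular $\norm\Psi_{C^p}\lesssim_p m^p$.
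\item For $|h|\le h_0$, the function $K_h$ is the constant $\kappa(\exp hX)$, which vanishes unless $|h|\lesssim\rho$. Moreover $\sigma^2:=\int_\RR\kappa(\exp hX)\,dh\asymp\rho$.
\item For every $x$ and $L\ge1$, the set $\{h\in[-L,L]:x\in E_h\}$ has measure $O(\rho L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $N/N_k\Gamma$ is compact, there is $r_1>0$ such that
\begin{equation}\label{eq:inj}
\text{if $\exp(v+zZ)$ fixes a point of $\cY$ and $|v|<r_1$, then $v=0$.}
\end{equation}

(1): In our coordinates, $U\in V$ acts as $\sum_ip_i(v)\partial_{v_i}+q(v)\partial_z$, where $p_i,q$ are polynomials and $q(0)=0$. Since $m\rho^2=1$, the operator $\rho U$ acts on functions $e(mz)f(v/\rho)$ as a differential operator in $v/\rho$ whose coefficients are polynomials bounded uniformly in $m$. So $\norm{U_1\cdots U_pb}_{L^2(N/\Gamma_k)}\lesssim\rho^{-p}$. By \eqref{eq:inj}, the terms in the sum defining $\Psi(a\Gamma)$ have disjoint supports. This gives (1).

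(2): If $h_0$ is small, then by \eqref{eq:inj} only the identity contributes to \eqref{eq:kernel}. As $X\in V$, we get the support statement and $|\sigma^2|\lesssim\rho$. The number $\sigma^2$ is real because $\kappa(g^{-1})=\overline{\kappa(g)}$.

For $n=\exp(v+zZ)$, the product $b(\exp(hX)n)\overline{b(n)}$ is a non-negative number times $e(O(m|h||v|))$. Where it is non-zero, we have $m|h||v|\lesssim\epsilon_0^2$. So $\operatorname{Re}\kappa(\exp hX)\ge0$. This function equals $1$ at $h=0$ and has derivative $O(\rho^{-1})$. Hence $\sigma^2\gtrsim\rho$.

(3): Suppose $x\in E_h\cap E_{h'}$ and $|h-h'|\le h_0$. Write $\phi_hx=gx$ and $\phi_{h'}x=g'x$ as in the definition of these sets. Then $g^{-1}\exp((h-h')X)g'$ fixes $x$, so it lies in $N_k$ by \eqref{eq:inj}. Therefore $|h-h'|\lesssim\rho$.
\end{proof}

Let $\one_t=\one_{[0,t]}$ for $t\ge0$ and $\one_t=-\one_{[t,0]}$ for $t<0$. With $\sigma>0$, put
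\[
I_x(w)=\sigma^{-1}\int w(s)\Psi(\phi_sx)\,ds,\qquad B_x(t)=I_x(\one_t)=\sigma^{-1}S_t\Psi(x).
\]

\section{The fractional equation for pair correlations}

\subsection{Main result}
\begin{theorem}\label{th:var}
There is $m_0$ such that for every $\epsilon>0$, $m\ge m_0$, $1\le\ell\le L$, $|t|\le L$ and $|t'|\le\ell$,
\[
\int_\cY\Big|\langle B_x(t),B_x(t')\rangle-\int_\RR\one_t\one_{t'}\Big|^2d\mu(x)\le C_\epsilon\,\rho^{1/2}\,\ell L^{1+\epsilon}.
\]
\end{theorem}

\subsection{A partial estimate}
In this subsection $k=3$. The vector $Y$ is central modulo $Z$, and it acts on $N_3$-invariant functions through a compact torus. So the $N_3$-invariant part of $L^2(\cY)$ is an orthogonal sum of $N$-invariant subspaces $\mathcal L_\nu$ on which $Y=2\pi\ii\nu$. The following is Wang's estimate \cite[Section 8]{Wa}, with two free parameters inserted.

\begin{lemma}\label{le:edge}
Let $\nu\ne0$ and let $u\in\mathcal L_\nu$ be smooth. For $0<r<\frac12$, $a\in\RR$ and $R>0$,
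\[
\norm u_{-r}^2\le C_rR^{-2r}\big(\norm u^2+R^2\nu^{-2}\norm{(W-\ii a)u}^2\big).
\]
\end{lemma}
\begin{proof}
Modulo $Z$, the vectors $X,W,Y$ span a Heisenberg algebra. By the Stone--von Neumann theorem, $\mathcal L_\nu$ is a space of vector-valued $L^2$ functions of $\xi\in\RR$, on which $X=2\pi\ii\xi$ and $W=\pm\nu\partial_\xi$. Hence
\[
\big|\partial_\xi\norm{u(\xi)}^2\big|=2|\nu|^{-1}\big|\operatorname{Re}\langle((W-\ii a)u)(\xi),u(\xi)\rangle\big| .
\]
Integrating, we get
\[
\sup_\xi\norm{u(\xi)}^2\le 2|\nu|^{-1}\norm u\,\norm{(W-\ii a)u}\le R^{-1}\big(\norm u^2+R^2\nu^{-2}\norm{(W-\ii a)u}^2\big).
\]
In $\int|\xi|^{-2r}\norm{u(\xi)}^2d\xi$ we use this bound for $|\xi|\le R$, and $|\xi|^{-2r}\le R^{-2r}$ for $|\xi|>R$.
\end{proof}

\subsection{Proof of Theorem \ref{th:var}}
We may assume $\epsilon\le\frac12$, and it is enough to prove the bound with $2\epsilon$ in place of $\epsilon$. Put $r=(1-\epsilon)/2$. Then $\rho^{2r}\le\rho^{1/2}$ and $\ell^{2-2r}\le\ell L^\epsilon$.

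\smallskip
\noindent\emph{\textbf{Step 1}: The diagonal.}
Let $w_h(s)=\one_t(s+h)\one_{t'}(s)$ and $A_hu=\int w_h(s)\,u\circ\phi_s\,ds$. Then
\begin{equation}\label{eq:gram}
\langle B_x(t),B_x(t')\rangle=\sigma^{-2}\int_{|h|\le2L}A_hK_h(x)\,dh .
\end{equation}
Up to sign, $w_h$ is the indicator of an interval of length at most $\ell$. So $|\widehat w_h(\xi)|\le\min(\ell,|\xi|^{-1})$, and
\begin{equation}\label{eq:Ah}
\norm{A_hu}\le\ell\norm u,\qquad\norm{A_hu}\le\ell^{1-r}\norm u_{-r}.
\end{equation}
Also $\int w_h=\int\one_t\one_{t'}+O(|h|)$. By Lemma \ref{le:probe}(2), the range $|h|\le h_0$ contributes $\int\one_t\one_{t'}+O(\rho)$ to \eqref{eq:gram}. In the remaining steps, $h$ ranges over $h_0<|h|\le2L$.

\smallskip
\noindent\emph{\textbf{Step 2}: The case $k=2$.}
For $v\in\Lambda$ choose a lift $\gamma_v\in\Gamma$. Let $\bar x$ be the image of $x$ in $\fa/\Lambda$. Then \eqref{eq:kernel} reads
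\[
K_h=\sum_{v\in\Lambda}\kappa(\exp(hX)\gamma_v)\,\psi_v,\qquad\psi_v(x)=e\big(m\,\omega(\bar x,v)\big).
\]
Here $\psi_v$ is an eigenfunction of $\phi$ with frequency $m\,\omega(\bar X,v)$. A vector $v$ occurs only if $|h\bar X+v|\lesssim\rho$. So for large $m$ the set $\Lambda'$ of vectors that occur does not contain $0$ and has $O(L)$ elements. Each of them occurs for a set of $h$ of measure $O(\rho)$.

Differences of elements of $\Lambda'\cup\{0\}$ have norm $O(L)$ and lie within $\rho_0$ of $\RR\bar X$. By (B), the numbers $\omega(\bar X,v)$, $v\in\Lambda'\cup\{0\}$, are $c'_\epsilon L^{-1-\epsilon}$-separated. In particular the $\psi_v$ are orthogonal, and
\begin{align*}
\Big\|\sigma^{-2}\int A_hK_h\,dh\Big\|^2
&\overset{(1)}{\lesssim}\ell^{2-2r}\sum_{v\in\Lambda'}|m\,\omega(\bar X,v)|^{-2r}\\
&\lesssim_\epsilon\ell^{2-2r}m^{-2r}\sum_{1\le i\lesssim L}(iL^{-1-\epsilon})^{-2r}
\overset{(2)}{\lesssim_\epsilon}\rho^{1/2}\ell L^{1+2\epsilon}.
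\end{align*}
Here (1) uses \eqref{eq:Ah} and $\sigma^2\asymp\rho$, and (2) uses $2r<1$.

\smallskip
\noindent\emph{\textbf{Step 3}: The case $k=3$.}
Put $Y_h=Y-2\pi\ii mh$ and $W_h=W-\pi\ii mh^2$. Let $\Psi_1,\Psi_2$ be $\Psi$ or derivatives of $\Psi$. Since $Z\Psi_1=2\pi\ii m\Psi_1$, formula \eqref{eq:Ad} gives
\begin{align*}
Y_h\langle\Psi_1\circ\phi_h,\Psi_2\rangle&=\langle(Y\Psi_1)\circ\phi_h,\Psi_2\rangle+\langle\Psi_1\circ\phi_h,Y\Psi_2\rangle,\\
W_h\langle\Psi_1\circ\phi_h,\Psi_2\rangle&=\langle((W+hY)\Psi_1)\circ\phi_h,\Psi_2\rangle+\langle\Psi_1\circ\phi_h,W\Psi_2\rangle .
\end{align*}
Let $P_h=1+\rho Y_h$. By Lemma \ref{le:probe}(1),
\begin{equation}\label{eq:Kbounds}
\norm{Y_h^2K_h}\lesssim\rho^{-2},\qquad\norm{P_hK_h}^2\lesssim\mu(E_h),\qquad\norm{W_hP_hK_h}^2\lesssim h^2\rho^{-2}\mu(E_h).
\end{equation}

The function $K_h$ is $N_3$-invariant. Write $K_h=K_h'+K_h''$, where $K_h'$ is the sum of its components in the spaces $\mathcal L_\nu$ with $|\nu|\ge m|h|/2$. The first bound in \eqref{eq:Kbounds} gives $\norm{K''_h}\lesssim(m|h|\rho)^{-2}=\rho^2h^{-2}$. So by \eqref{eq:Ah}, the contribution of $K_h''$ to \eqref{eq:gram} has norm $O(\rho\ell)$, which is acceptable.

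Apply Lemma \ref{le:edge} with $R=\rho^{-1}$ and $a=\pi mh^2$ to each component of $P_hK_h'$. Summing over $\nu$ and using \eqref{eq:Kbounds} and $m\rho^2=1$, we get
\begin{equation}\label{eq:Kfrac}
\norm{P_hK_h'}^2_{-r}\lesssim_\epsilon\rho^{2r}\big(\norm{P_hK_h}^2+(\rho mh)^{-2}\norm{W_hP_hK_h}^2\big)\lesssim\rho^{2r}\mu(E_h).
\end{equation}
On $\mathcal L_\nu$, the operator $P_h$ is the scalar $p(h,\nu)=1+2\pi\ii\rho(\nu-mh)$. It satisfies $\int_\RR|p(h,\nu)|^{-2}dh\lesssim(\rho m)^{-1}=\rho$. Therefore
\[
\Big\|\int A_hK'_h\,dh\Big\|^2\overset{(1)}{\lesssim}\rho\int\norm{A_hP_hK_h'}^2dh\overset{(2)}{\lesssim_\epsilon}\rho\cdot\ell^{2-2r}\rho^{2r}\cdot\rho L .
\]
Here (1) is the Cauchy--Schwarz inequality in $h$, applied in each $\mathcal L_\nu$ separately. In (2) we use \eqref{eq:Ah}, \eqref{eq:Kfrac} and Lemma \ref{le:probe}(3). Multiplying by $\sigma^{-4}\asymp\rho^{-2}$ finishes the proof.\qed

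\section{Separation of ergodic integrals}\label{sec:sep}

\subsection{Notation}
Let $j\geq1$ and $T=2^j$. Take $C_\epsilon\ge1$ in Theorem \ref{th:var}. Let $m_j$ be the least integer $m\ge m_0$ such that
\begin{equation}\label{eq:mj}
m^{-1/4}\inf_{\epsilon>0}C_\epsilon(4T)^\epsilon\le j^{-24}.
\end{equation}
Then $m_j\ge j$ and $\log m_j=o(j)$. In this section $j$ is large and $m=m_j$.

Let $\eta>0$ be a small absolute constant. A point $x$ is \emph{regular} if
\begin{equation}\label{eq:reg}
\Big|\langle B_x(t),B_x(t')\rangle-\int\one_t\one_{t'}\Big|\le\eta\sqrt{\ell\ell'}
\end{equation}
for all $\ell,\ell'\in\{1,2,4,\dots,4T\}$, $|t|\le\ell$ and $|t'|\le\ell'$. Let $\cG_j$ be the closed set of regular points, and put $\cG_{j,t}=\cG_j\cap\phi_{-t}\cG_j$.

Let $w,w'$ be complex functions supported in $[-\ell,\ell]$ and $[-\ell',\ell']$, where $1\le\ell,\ell'\le4T$. Let $\TV$ denote total variation on $\RR$. If $\TV(w)<\infty$, then $I_x(w)=-\int B_x(t)\,dw(t)$ and $w=-\int\one_t\,dw(t)$. So for regular $x$,
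\begin{equation}\label{eq:BV}
\Big|\langle I_x(w),I_x(w')\rangle-\int w\overline{w'}\Big|\le2\eta\,\TV(w)\TV(w')\sqrt{\ell\ell'} .
\end{equation}

\subsection{Main result}
\begin{theorem}\label{th:sep}
For all large $j$:
\begin{enumerate}
\item $\mu(\cY\setminus\cG_j)\lesssim j^{-6}$;
\item the set of $(t,x,x')$ such that
\[
T/2\le|t|\le2T,\qquad x,x'\in\cG_{j,t},\qquad\norm{B_x(t)-B_{x'}(t)}\le T^{1/100}
\]
has measure $O(T^{-3/100})$ with respect to $dt\,d\mu\,d\mu$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{th:sep}(1)}
We have $\int\norm{B_x(u)}^4d\mu\lesssim u^2$ for $|u|\le4T$. For $|u|\ge1$ this follows from Theorem \ref{th:var} and \eqref{eq:mj}. For $|u|\le1$, Lemma \ref{le:probe}(3) gives the pointwise bound $\norm{B_x(u)}^2\lesssim\sigma^{-2}|u|\rho\lesssim|u|$. Note also that $B_x(t+u)-B_x(t)=B_{\phi_tx}(u)$.

Choose an integer $p$ with $2^{-p}\asymp j^{-8}$. For $|t|\le\ell$, let $t_*$ be the largest point of $2^{-p}\ell\ZZ$ not exceeding $t$. The interval $[t_*,t]$ is a union of dyadic intervals, with at most one of each length $2^{-i}\ell$, $i>p$. Hence
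\[
\Big\|\sup_{|t|\le\ell}\norm{B_x(t)-B_x(t_*)}\Big\|_{L^4(\mu)}\lesssim\sum_{i>p}\big(2^i(2^{-i}\ell)^2\big)^{1/4}\lesssim2^{-p/4}\sqrt\ell .
\]
So the supremum is at most $\frac\eta{10}\sqrt\ell$ outside a set of measure $O(j^{-8})$.

For given $\ell,\ell'$ there are $O(j^{16})$ pairs of grid points. By Theorem \ref{th:var}, \eqref{eq:mj} and Chebyshev's inequality, \eqref{eq:reg} holds at all of them with $\eta/10$ in place of $\eta$, outside a set of measure $O(j^{-8})$. Replacing $t,t'$ by their grid points changes $\int\one_t\one_{t'}$ by $O(2^{-p/2}\sqrt{\ell\ell'})$. These three bounds imply \eqref{eq:reg}. Finally, there are $O(j^2)$ pairs $(\ell,\ell')$.\qed

\subsection{Three lemmas}
Let $t\in[T/2,2T]$ and define
\[
g(\zeta,s,u)=\exp\Big(\frac{\zeta Z}m\Big)\exp\Big(\frac{sY}{mt}\Big)\exp(uX).
\]
By \eqref{eq:triple},
\begin{equation}\label{eq:law}
g(\zeta_2,s_2,u_2)\,g(\zeta_1,s_1,u_1)^{-1}=g\Big(\zeta_2-\zeta_1-\frac{s_1(u_2-u_1)}t,\ s_2-s_1,\ u_2-u_1\Big).
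\end{equation}

\begin{lemma}\label{le:local}
Let $x\in\cG_{j,t}$, $y=\phi_tx$ and $x'=g(\zeta,s,u)x$, where $|\zeta|,|s|\le\eta$. Assume that $\norm{B_{x'}(t)-B_x(t)}\le2T^{1/100}$. Then, with an absolute constant $C$:
\begin{enumerate}
\item if $u=0$, then $|\zeta|+|s|\le CT^{1/100-1/2}$;
\item if $T^{1/4}\le u\le\eta T$, then $\norm{B_y(u)-B_x(u)}\le C\sqrt{\eta u}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:triple},
\[
\Psi(\phi_\tau x')=e(\zeta+s\tau/t)\,\Psi\big(\exp(sY/(mt))\,\phi_{\tau+u}x\big).
\]
By Lemma \ref{le:probe}(1), dropping $\exp(sY/(mt))$ changes $B_{x'}(t)$ by $O(\sigma^{-1}m^{-1}\rho^{-1})=o(1)$. So, with $q(\tau)=e(\zeta+s(\tau-u)/t)$,
\[
B_{x'}(t)=I_x(q\one_{[u,t+u]})+o(1).
\]
The implied constants in the rest of the proof are absolute.

Put $\delta=|\zeta|+|s|$, $w=(q-1)\one_{[0,t]}$ and $\mathbf a=I_x(w)=I_y(w(\cdot+t))$. We have $\TV(w)\lesssim\delta$ and $\int|w|^2\asymp\delta^2T$. Since $\eta$ is small, \eqref{eq:BV} gives $\norm{\mathbf a}\asymp\delta\sqrt T$. If $u=0$, then $B_{x'}(t)-B_x(t)=\mathbf a+o(1)$. This proves (1).

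For (2), put $\mathbf b=B_y(u)-B_x(u)$ and write $\one_{[u,t+u]}=\one_{[0,t]}+\one_{[t,t+u]}-\one_{[0,u]}$. On the two short intervals, $q-1$ has size and variation $O(\eta)$. Applying \eqref{eq:BV} at $x$ and at $y$, we get
\[
B_{x'}(t)-B_x(t)=\mathbf a+\mathbf b+O(\eta\sqrt u)+o(1).
\]
Hence $\norm{\mathbf a+\mathbf b}\lesssim\sqrt{\eta u}$ for large $T$. Again by \eqref{eq:BV} at $x$ and at $y$,
\[
|\langle\mathbf a,\mathbf b\rangle|\lesssim\delta u+\eta\delta\sqrt{Tu}\lesssim\sqrt{\eta u}\,\norm{\mathbf a}.
\]
Since $\norm{\mathbf a}^2=\langle\mathbf a,\mathbf a+\mathbf b\rangle-\langle\mathbf a,\mathbf b\rangle$, we obtain $\norm{\mathbf a}\lesssim\sqrt{\eta u}$. Therefore $\norm{\mathbf b}\lesssim\sqrt{\eta u}$.
\end{proof}

Let $n=\lfloor j/20\rfloor$, and consider the set of scales
\[
\mathcal S=\{2^{10i}T^{1/4}:\ 0\le i<n\}.
\]
Each $\ell\in\mathcal S$ satisfies $2^{10}\ell\le T^{3/4}$. For $x\in\cG_{j,t}$, we call $(x,t)$ \emph{resonant at $\ell$} if
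\begin{equation}\label{eq:res}
\norm{B_{\phi_tx}(u)-B_x(u)}\le\sqrt\ell/100\qquad\text{for some }u\in[\ell,32\ell].
\end{equation}

\begin{lemma}\label{le:res}
If $(x,t_1)$ and $(x,t_2)$ are resonant at $\ell\in\mathcal S$, then $t_2-t_1\notin[32\ell,2^{10}\ell]$.
\end{lemma}
\begin{proof}
Put $y_i=\phi_{t_i}x$, and let $u_1,u_2$ be given by \eqref{eq:res}. Regularity of $x$ gives $\norm{B_x(u_i)}\le6\sqrt\ell$ and $|\langle B_x(u_1),B_x(u_2)\rangle|\ge\ell-O(\eta\ell)$. Hence
\[
|\langle B_{y_1}(u_1),B_{y_2}(u_2)\rangle|\ge\ell/2 .
\]
Suppose $d=t_2-t_1\in[32\ell,2^{10}\ell]$. Then $B_{y_2}(u_2)=I_{y_1}(\one_{[d,d+u_2]})$, and $[d,d+u_2]$ does not overlap $[0,u_1]$. By \eqref{eq:BV} at $y_1$, the same inner product is $O(\eta\ell)$. For small $\eta$ this is a contradiction.
\end{proof}

\begin{lemma}\label{le:gaps}
Let $d_1,\dots,d_{p+1}>0$ satisfy $32d_i\le d_{i+1}$, and let $E$ be a subset of an interval of length $d_{p+1}$. Suppose that for each $i\le p$ no two points of $E$ have distance in $[d_i,32d_i]$. Then $E$ has outer measure at most $16^{-p}d_{p+1}$.
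\end{lemma}
\begin{proof}
An interval of length $d_{i+1}$ is covered by at most $2d_{i+1}/(32d_i)$ intervals of length $32d_i$. Each of them meets $E$ inside an interval of length $d_i$. So passing from a cover at length $d_{i+1}$ to a cover at length $d_i$ divides the total length by at least $16$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sep}(2)}
Since $B_{\phi_tx}(-t)=-B_x(t)$, it is enough to treat $t>0$. Call $(x,t)$ \emph{resonant} if it is resonant at $n/2$ or more scales of $\mathcal S$.

\smallskip
\noindent\emph{\textbf{Step 1}: Resonant pairs are rare.}
Fix $x$ and $\mathcal S'\subset\mathcal S$ with $\#\mathcal S'\ge n/2$. By Lemmas \ref{le:res} and \ref{le:gaps}, the times $t$ for which $(x,t)$ is resonant at every $\ell\in\mathcal S'$ have measure $O(4^{-n}T)$. There are at most $2^n$ sets $\mathcal S'$. So the resonant pairs have measure $O(2^{-n}T)$.

\smallskip
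\noindent\emph{\textbf{Step 2}: Preimages of balls.}
Fix $t$ and $\mathbf v\in\cH$, and let
\[
\mathcal A=\{x\in\cG_{j,t}:\ \norm{B_x(t)-\mathbf v}\le T^{1/100}\}.
\]
For $\mathcal S'\subset\mathcal S$, let $\mathcal A(\mathcal S')$ consist of those $x\in\mathcal A$ for which $(x,t)$ is resonant at no scale of $\mathcal S'$. We claim that
\begin{equation}\label{eq:ball}
\mu(\mathcal A(\mathcal S'))\lesssim16^{-\#\mathcal S'}\,T^{1/50-1}.
\end{equation}
For $x_0\in\cY$ let
\[
\Omega=\{(\zeta,s,u)\in[0,\eta/2]^2\times[0,\eta T]:\ g(\zeta,s,u)x_0\in\mathcal A(\mathcal S')\}.
\]
By \eqref{eq:law}, Lemma \ref{le:local} applies to any two points of $\Omega$, with the one having smaller $u$ in the role of $x$.

By part (1) of that lemma, each slice $\{u=\mathrm{const}\}$ of $\Omega$ has area $O(T^{1/50-1})$. By part (2), if the $u$-coordinates of two points differ by an element of $[\ell,32\ell]$, then the first point satisfies \eqref{eq:res}, provided $C\sqrt{32\eta}\le1/100$. This is excluded for $\ell\in\mathcal S'$. So by Lemma \ref{le:gaps}, the projection of $\Omega$ to the $u$-axis has outer measure at most $16^{-\#\mathcal S'}\eta T$.

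Thus the proportion of the box occupied by $\Omega$ is bounded by the right side of \eqref{eq:ball}. By invariance of $\mu$, the average of this proportion over $x_0$ is $\mu(\mathcal A(\mathcal S'))$. This proves \eqref{eq:ball}.

Taking $\mathcal S'=\emptyset$, and then summing over the sets with $\#\mathcal S'\ge n/2$, we get
\begin{equation}\label{eq:two}
\mu(\mathcal A)\lesssim T^{1/50-1},\qquad\mu\{x\in\mathcal A:(x,t)\text{ is not resonant}\}\lesssim2^{-n}T^{1/50-1}.
\end{equation}

\smallskip
\noindent\emph{\textbf{Step 3}: Conclusion.}
For the triples with $(x,t)$ resonant, we integrate first in $x'$. We use the first bound of \eqref{eq:two} with $\mathbf v=B_x(t)$, and then Step 1. For the other triples, we integrate first in $x$ and use the second bound with $\mathbf v=B_{x'}(t)$. Both contributions are $O(2^{-n}T^{1/50})=O(T^{-3/100})$.\qed

\section{Proof of Theorem \ref{th:main}}

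\subsection{The random function}
Write $\Psi_j$ and $\sigma_j$ for the objects of Section \ref{sec:probe} with $m=m_j$. We now return to $\cX$, and pull back $\Psi_j$ and $\cG_j$ from $\cY$. The factor map intertwines the flows and preserves Haar measure, so Theorem \ref{th:sep} remains true on $\cX$.

Let $(\mathbf e_i)$ be an orthonormal basis of $\cH$, viewed as a real Hilbert space. Let $\xi_0$ and $\xi_{j,i}$ be independent standard Gaussian variables. Define
\[
\beta=\xi_0+\sum_{j\ge1}a_j\beta_j,\qquad\beta_j(x)=\sum_i\xi_{j,i}\operatorname{Re}\langle\Psi_j(x),\mathbf e_i\rangle,\qquad a_j=\exp\big(-\sqrt{j\log m_j}\big).
\]
By Lemma \ref{le:probe}(1), the $L^2$ Sobolev norm of order $p$ of $\beta_j$ has second moment $O(m_j^{2p})$. Since $\log m_j=o(j)$, we have $a_jm_j^p\le m_j^{-2}\le j^{-2}$ for large $j$. So $\beta$ is almost surely smooth. On the other hand,
\begin{equation}\label{eq:aj}
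a_j\sigma_j=2^{-o(j)}.
\end{equation}
Fix $\alpha_0$ and put $\alpha=\alpha_0+\beta$.

\subsection{A decomposition of the spectral measures}
Take a smooth non-negative partition of unity $1=\sum_{j\ge0}\chi_j$ on $\RR$. We require that $\chi_0$ be supported in $[-2,2]$ and that $\chi_j(t)=\chi(2^{-j}t)$ for $j\ge1$, with $\chi$ supported in $\{\frac12\le|t|\le2\}$. For bounded measurable $f,f'$ put
\[
D_j[f,f'](\theta)=\int_\RR\chi_j(t)\int_\cX e\big(-\theta S_t\alpha(x)\big)f(\phi_tx)\overline{f'(x)}\,d\mu\,dt .
\]

\begin{lemma}\label{le:dec}
Suppose $\alpha\ge c>0$. Let $\mathfrak m_{f,f'}$ be the spectral measure of the pair $F=f/\alpha$, $F'=f'/\alpha$ for $h^\alpha$. Then:
\begin{enumerate}
\item $\mathfrak m_{f,f'}=\sum_jD_j[f,f']$ as distributions on $\RR$;
\item $\norm{D_j[f,f']}_{L^1(\RR)}\lesssim c^{-1}\norm f_{L^2(\mu)}\norm{f'}_{L^2(\mu)}$, uniformly in $j$.
\end{enumerate}
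\end{lemma}
\begin{proof}
Define $t(x,\tau)$ by $S_{t(x,\tau)}\alpha(x)=\tau$. For $a\in\RR$, the formula
\[
U^a_\tau F(x)=e\big(a\,t(x,\tau)\big)F(h^\alpha_\tau x)
\]
defines a strongly continuous unitary group on $L^2(\alpha\mu)$. Write $\langle U^a_\tau F,F'\rangle=\int e(\theta\tau)\,d\mathfrak m^a(\theta)$. Then $\mathfrak m^0=\mathfrak m_{f,f'}$, and $\mathfrak m^a$ has total variation at most $\norm F\norm{F'}\le c^{-1}\norm f\norm{f'}$.

Let $\psi$ be a Schwartz function and $\widehat\psi(\tau)=\int\psi(\theta)e(-\theta\tau)d\theta$. The substitution $\tau=S_t\alpha(x)$ gives
\begin{equation}\label{eq:subst}
\int\psi\,d\mathfrak m^a=\int\widehat\psi(\tau)\langle U^a_\tau F,F'\rangle\,d\tau=\iint e(at)\,\widehat\psi(S_t\alpha(x))f(\phi_tx)\overline{f'(x)}\,d\mu\,dt .
\end{equation}
The last integral converges absolutely, because $|S_t\alpha|\ge c|t|$. Taking $a=0$ and inserting $\sum_j\chi_j(t)$ gives (1).

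Multiplying \eqref{eq:subst} by $\widehat\chi_j(a)$ and integrating in $a$ gives
\[
\Big|\int\psi\,D_j[f,f']\,d\theta\Big|\le\norm{\widehat\chi_j}_{L^1}\norm\psi_\infty\,c^{-1}\norm f\norm{f'}.
\]
The norms $\norm{\widehat\chi_j}_{L^1}$ are bounded, so (2) follows.
\end{proof}

\begin{proposition}\label{po:tail}
Let $c>0$ and let $J\subset\RR\setminus\{0\}$ be a compact interval. For all non-random measurable $f,f'$ with $|f|,|f'|\le1$, and all $j\ge0$,
\[
\EE\Big[\one_{\{\alpha\ge c\}}\norm{D_j[f,f']}_{L^1(J)}\Big]\le C_{c,J}\,(1+j)^{-3}.
\]
\end{proposition}
\begin{proof}
Since $|D_j|\lesssim2^j$, we may assume that $j$ is large. Put $\widetilde D=D_j[f\one_{\cG_j},f'\one_{\cG_j}]$. By Lemma \ref{le:dec}(2) and Theorem \ref{th:sep}(1), on $\{\alpha\ge c\}$ we have
\[
\norm{D_j[f,f']-\widetilde D}_{L^1(\RR)}\lesssim c^{-1}j^{-3}.
\]
Write $\widetilde D(\theta)=\int\chi_j(t)e(-\theta\xi_0t)M(t)\,dt$, where
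\[
M(t)=\int_{\cG_{j,t}}e\big(-\theta S_t(\alpha-\xi_0)(x)\big)f(\phi_tx)\overline{f'(x)}\,d\mu
\]
does not depend on $\xi_0$. For $\theta\in J$ and $T=2^j$,
\begin{align*}
\EE|\widetilde D(\theta)|^2&\overset{(1)}{\le}|\theta|^{-1}\int\chi_j(t)^2\,\EE|M(t)|^2dt\\
&\overset{(2)}{\le}|\theta|^{-1}\int\chi_j(t)^2\iint_{\cG_{j,t}^2}\exp\big(-2\pi^2\theta^2a_j^2\sigma_j^2\norm{B_x(t)-B_{x'}(t)}^2\big)\,d\mu\,d\mu\,dt\\
&\overset{(3)}{\le}C_J\,T^{-3/100}.
\end{align*}
Here (1) is Plancherel's theorem in $\xi_0$, whose density is at most $1$. In (2) we expand the square. The variable $S_t\beta(x)-S_t\beta(x')$ is a centered Gaussian of variance at least $a_j^2\sigma_j^2\norm{B_x(t)-B_{x'}(t)}^2$, and the non-random factors have modulus at most $1$. In (3) we use Theorem \ref{th:sep}(2). Outside the set considered there, the exponential is at most $\exp(-T^{1/100})$ for large $j$, by \eqref{eq:aj}.

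Integrating $\EE|\widetilde D(\theta)|$ over $J$ finishes the proof.
\end{proof}

\subsection{Absolute continuity}
By Proposition \ref{po:tail} and Lemma \ref{le:dec}(1), almost surely on $\{\alpha>0\}$ the measure $\mathfrak m_{f,f'}$ is absolutely continuous on $\RR\setminus\{0\}$, with density
\[
D[f,f']=\sum_jD_j[f,f'].
\]
We apply this to a countable family of functions with dense span. The flow $h^\alpha$ has the same orbits as $\phi$, so it is ergodic, and the spectral subspace of $\{0\}$ consists of the constants. Hence their orthogonal complement is a direct integral $\int^\oplus H_\theta\,d\theta$ over Lebesgue measure. It remains to prove that $\dim H_\theta=\infty$ for almost every $\theta$.

\subsection{Infinite multiplicity}
As in the criterion of Fayad, Forni and Kanigowski \cite{FFK}, we use functions on a flow box whose cross-correlations are small. The uniformity of Proposition \ref{po:tail} in $f,f'$ allows us to choose them at random.

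Take a small compact disc $\Sigma$ transverse to the flow and $r_0>0$ such that $(y,s)\mapsto\phi_sy$ is injective on $\Sigma\times[0,r_0]$. On the image we have $\mu=\mu_\Sigma\otimes ds$ for a smooth measure $\mu_\Sigma$. For each $n$, partition $\Sigma$ into finitely many Borel cells of diameter at most $1/n$. Let $Q_1,Q_2,\dots$ be the flow boxes over these cells. Fix $p\geq1$ and put
\[
f_i=\sum_a\varepsilon_{i,a}\one_{Q_a},\qquad1\le i\le p,
\]
where the $\varepsilon_{i,a}$ are independent uniform signs, independent of $\beta$.

For fixed $\alpha,\theta,t$, the inner integral in $D_j[f_i,f_{i'}]$ is $\sum_{a,b}\varepsilon_{i,a}\varepsilon_{i',b}\,c_{ab}$, where
\[
c_{ab}=\int_{\phi_{-t}Q_a\cap Q_b}e(-\theta S_t\alpha)\,d\mu .
\]
Its variance in the signs is at most $2\sum|c_{ab}|^2\le2\max_a\mu(Q_a)$, which tends to $0$ as $n\to\infty$. Its mean is $\delta_{ii'}\sum_ac_{aa}$.

The flow has no periodic orbits. So a point $x=\phi_sy$ of the flow box and its image $\phi_tx$ lie in a common $Q_a$ for infinitely many $n$ only if $s+t\in[0,r_0]$, and in that case they do so for all $n$. By bounded convergence,
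\[
\sum_ac_{aa}\longrightarrow\int_\Sigma\int_{\{s:\ s,\,s+t\in[0,r_0]\}}e\big(-\theta(S_{s+t}\alpha(y)-S_s\alpha(y))\big)\,ds\,d\mu_\Sigma(y).
\]
The integral of the right side over $t\in\RR$ is
\[
D_\infty(\theta)=\int_\Sigma\Big|\int_0^{r_0}e\big(-\theta S_s\alpha(y)\big)\,ds\Big|^2d\mu_\Sigma(y).
\]
This function is real analytic and positive at $0$, so it is positive almost everywhere.

We use bounded convergence for each $j$, and Proposition \ref{po:tail} for the tail of the sum over $j$. This gives
\[
\EE\Big[\one_{\{\alpha\ge c\}}\big\|D[f_i,f_{i'}]-\delta_{ii'}D_\infty\big\|_{L^1(J)}\Big]\longrightarrow0\qquad(n\to\infty),
\]
where the expectation now includes the signs. Hence $\det(D[f_i,f_{i'}])$ converges in measure to $D_\infty^p$ on $\{\alpha\ge c\}\times J$. So for almost every $(\beta,\theta)$ in this set, the determinant is non-zero for some $n$ and some choice of signs.

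There are only countably many such choices. For each of them and almost every $\theta$, the matrix $(D[f_i,f_{i'}](\theta))$ is the Gram matrix of the components of the vectors $f_i/\alpha$ in $H_\theta$. Thus, almost surely on $\{\alpha\geq c\}$, we have $\dim H_\theta\ge p$ for almost every $\theta\in J$. Since $p$, $c$ and $J$ are arbitrary, the second assertion of Theorem \ref{th:main} follows.

\subsection{Prevalence}
It remains to see that the exceptional set is Borel. After conjugation by $\sqrt\alpha$, the Koopman representation of $h^\alpha$ acts on $L^2(\mu)$ and depends continuously on $\alpha$. Countable Lebesgue spectrum means that it lies in one particular orbit of the unitary group, acting by conjugation on the Polish space of unitary representations of $\RR$. Orbits of Borel actions of Polish groups are Borel \cite[Theorem 15.14]{Ke}. This completes the proof of Theorem \ref{th:main}.\qed

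\section{Proof of Theorem \ref{th:ex}}

\subsection{Notation}
Let $\epsilon_1,\dots,\epsilon_4$ be the standard basis of $\RR^4$, and let $\omega=dx_1\wedge dx_3+dx_2\wedge dx_4$. Let $\fn=\RR^4\oplus\RR Z$, with $Z$ central and $[U,U']=\omega(U,U')Z$. Let $\Gamma$ be generated by the elements $\exp\epsilon_i$. Then $\Lambda=\ZZ^4$ and $\Gamma\cap\exp(\RR Z)=\exp(\ZZ Z)$.

\subsection{Proof strategy}
We choose $X$ so that, on every time scale, one lattice vector is an almost period of the orbit. It forces cancellation in smoothed ergodic integrals outside a small set. The choice of $X$ is in the spirit of Khintchine's singular vectors and of the divergent trajectories of Weiss \cite{We}.

\subsection{The proof}
\emph{\textbf{Step 1}: The vector $X$.}
We construct $v_n\in\ZZ^4$ such that
\[
\omega(v_n,v_{n+1})=0,\qquad\omega(v_n,v_{n+2})\ne0,\qquad\det(v_n,\dots,v_{n+3})\ne0 .
\]
Start with $v_1=\epsilon_1$, $v_2=\epsilon_2$, $v_3=10\epsilon_3$, and write $q_n=|v_n|$.

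Suppose $v_1,\dots,v_n$ are chosen. The hyperplane $H=\ker\omega(v_n,\cdot)$ is spanned by integer vectors of norm at most $q_n$. The forms $\omega(v_{n-1},\cdot)$ and $\det(v_{n-2},v_{n-1},v_n,\cdot)$ both vanish at $v_n$. Neither vanishes identically on $H$: the first because $v_{n-1}$ and $v_n$ are independent, the second because $v_{n-2}\notin H$. So both are non-zero at some integer vector $w_n\in H$ with $|w_n|\le2q_n$. Put
\[
v_{n+1}=\lceil q_n^4\rceil v_n+w_n .
\]
Then $q_{n+1}\asymp q_n^5$, and $v_n/q_n$ converges to a vector $X\in\RR^4$ with
\begin{equation}\label{eq:approx}
|q_nX-v_n|\lesssim q_n^{-3},\qquad|\omega(v_n,X)|=\Big|\omega\Big(v_n,X-\frac{v_{n+1}}{q_{n+1}}\Big)\Big|\lesssim q_{n+1}^{-3}.
\end{equation}

Let $l$ be a non-zero integer linear form. Let $n$ be the least index with $|l|\,|q_iX-v_i|\le\frac12$ for all $i\ge n$. Then $q_{n+3}\lesssim|l|^\tau$ for a fixed $\tau$. Some $i\in\{n,\dots,n+3\}$ has $l(v_i)\ne0$, and so $|l(X)|\ge1/(2q_i)$. Thus $X$ is Diophantine.

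\smallskip
\noindent\emph{\textbf{Step 2}: Smoothed ergodic integrals.}
We claim that for large $T$ there is a set $\mathcal B_T$ of measure $O(T^{-1/20})$ with the following property. Let $f$ be smooth with zero average on the central circles, and let $\psi$ be smooth and supported in $[-4,4]$. Then
\begin{equation}\label{eq:small}
\Big|\int\psi(t/T)f(\phi_tx)\,dt\Big|\le C_f\norm\psi_{C^{11}}T^{-1}\qquad\text{for }x\notin\mathcal B_T .
\end{equation}
Choose $n$ with $q_n^2\le T<q_{n+1}^2$, and put $q=q_n$, $v=v_n$ and $U=qX-v$. By \eqref{eq:approx},
\begin{equation}\label{eq:three}
q/T\le T^{-1/2},\qquad|U|\lesssim T^{-3/10},\qquad T|\omega(v,X)|\lesssim T^{-1/2}.
\end{equation}
Since $\exp v\in\Gamma\exp(\RR Z)$, we have
\[
\phi_qx=\exp(\vartheta(x)Z)\exp(U)x,\qquad\vartheta(x)=\omega(v,\bar x)+\mathrm{const}\in\RR/\ZZ .
\]
The function $\vartheta$ is uniformly distributed, and $\vartheta(\phi_tx)=\vartheta(x)+t\,\omega(v,X)$. Let $\mathcal B_T$ be the set where $|e(m\vartheta)-1|<T^{-1/10}$ for some integer $1\le m\le T^{1/20}$. It has the required measure.

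Write $f=\sum_{m\ne0}f_m$ with $Zf_m=2\pi\ii mf_m$. The terms with $|m|>T^{1/20}$ have sum $O_f(T^{-2})$ in the uniform norm, so they may be ignored. Fix $0<|m|\le T^{1/20}$. For a smooth function $A(t,y)$, compactly supported in $t$ and satisfying $ZA=2\pi\ii mA$, put
\begin{align*}
\mathcal I[A](x)&=\int A(t,\phi_tx)\,dt,\\
L_sA(t,y)&=e\Big(m\,\omega(v,X)\big(st+\tfrac12s(s-1)q\big)\Big)A\big(t+sq,\exp(sU)y\big).
\end{align*}
The substitution $t\mapsto t+q$ gives $\mathcal I[A]=e(m\vartheta)\,\mathcal I[L_1A]$. Iterating,
\begin{equation}\label{eq:iter}
\big(e(-m\vartheta)-1\big)^{11}\mathcal I[A]=\mathcal I\big[(L_1-1)^{11}A\big].
\end{equation}

We have $L_1^i=L_i$ for integers $i\geq0$. So $(L_1-1)^{11}A$ is a finite difference in $s$, and it is bounded by $\sup_{0\le s\le11}|\partial_s^{11}L_sA|$. Take $A(t,y)=\psi(t/T)f_m(y)$. By \eqref{eq:three}, each derivative in $s$ gains a factor $O(T^{-3/10})$. The support in $t$ has length $O(T)$. Hence, outside $\mathcal B_T$, \eqref{eq:iter} gives
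\[
|\mathcal I[A]|\lesssim T^{11/10}\cdot T\cdot T^{-33/10}\norm\psi_{C^{11}}\norm f_{C^{11}}=T^{-6/5}\norm\psi_{C^{11}}\norm f_{C^{11}} .
\]
Summing over $m$ proves \eqref{eq:small}.

\smallskip
\noindent\emph{\textbf{Step 3}: The transfer function.}
Let $\alpha$ be smooth and positive, with mean $\bar\alpha$. Its average over the central circles is a smooth function on the torus. Since $X$ is Diophantine, this average is $\bar\alpha$ plus a smooth coboundary. Let $f$ be $\alpha$ minus this average.

Take a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
u_T(x)=-\int_0^\infty\chi(t/T)f(\phi_tx)\,dt .
\]
For $T>2|s|$ we have
\[
u_T(\phi_sx)-u_T(x)=S_sf(x)-\int_\RR\Big(\chi\Big(\frac{t-s}T\Big)-\chi\Big(\frac tT\Big)\Big)f(\phi_tx)\,dt .
\]
By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many of the sets $\mathcal B_{2^j}$. For such $x$ we apply \eqref{eq:small} to $u_{2T}-u_T$ and to the last integral. It follows that $u_{2^j}(x)$ converges, and that $u_{2^j}(\phi_sx)-u_{2^j}(x)\to S_sf(x)$ locally uniformly in $s$. The points with these two properties form an invariant Borel set of full measure.

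Adding the toral transfer function to the limit, we obtain a measurable $u$ with $S_s\alpha=s\bar\alpha+u\circ\phi_s-u$ on this set, for all $s$. So $h^\alpha$ is measurably trivial. The map $x\mapsto\phi_{u(x)/\bar\alpha}(x)$ conjugates $h^\alpha_\tau$ to $\phi_{\tau/\bar\alpha}$.\qed

\appendix
\section{Proof of Corollary \ref{cor:main}}\label{sec:app}
We check that $X$ is admissible in each case.

(1): Let $\vartheta$ be the slope and $v=(q,p)$. Then $\omega(\bar X,v)$ is a fixed non-zero multiple of $q\vartheta-p$. So (B) holds.

(2): Almost every $\bar X$ gives an ergodic flow. Fix a rational $\lambda\neq0$, put $d=\dim\fa$, and let $\mathcal K\subset\fa$ be a compact set disjoint from the radical of $\omega$. For large $v\in\Lambda$, consider the vectors $\bar X\in\mathcal K$ such that
\begin{equation}\label{eq:bad}
\dist(v,\RR\bar X)\le1,\qquad|\omega(\bar X,v)|\le|v|^{-1-\epsilon}.
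\end{equation}
They lie within distance $O(|v|^{-1})$ of the line $\RR v$. If there are any, then the form $\omega(\cdot,v)$, which vanishes on this line, has norm $\gtrsim|v|$. So they form a set of measure $O(|v|^{-(d-2)}|v|^{-2-\epsilon})$. This is summable over $v\in\Lambda$.

Hence, for almost every $\bar X$ and every $\epsilon>0$, only finitely many $v$ satisfy \eqref{eq:bad}. The non-zero solutions with $\omega(\bar X,v)=0$ do not depend on $\epsilon$, and they do not lie on $\RR\bar X$. We exclude them by taking $\rho_0$ small. The other solutions are absorbed by $c_\epsilon$. So (B) holds.

(3): Choose $W$ such that $\bar X,\bar W$ is a basis of $\fa$. The line $\fn_2/\fn_3$ is spanned by $[X,W]$, and also by a rational vector $Y_0$. The map $\bar U\mapsto[U,Y_0]$ from $\fa$ onto $\fn_3/\fn_4\ne0$ is rational. Its kernel is therefore a proper rational subspace, which cannot contain $\bar X$. So $[X,[X,W]]\notin\fn_4$, and (A) holds.\qed

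\end{document}
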